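\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\forces}{\Vdash}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\NS}{\mathrm{NS}_{\omega_1}}
\newcommand{\Ulam}{\mathrm{Ulam}}
\newcommand{\Pow}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmh}{Theorem}
\newtheorem{corh}[thmh]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
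\newtheorem{rem}[thm]{Remark}
\newtheorem{defnh}[thmh]{Definition}
\newtheorem{queh}[thmh]{Question}

\title{Ulam's Problem on Families of Measures\\ Without $\omega_1$-Dense Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ulam asked whether $\aleph_1$ many $\sigma$-additive two-valued measures can together measure all subsets of an uncountable cardinal $\kappa$ below the least weakly inaccessible. Taylor showed that for \emph{normal} measures on $\omega_1$ this amounts to the existence of an $\omega_1$-dense ideal. We treat the problem as it was posed. We prove in $\ZFC$ that the answer does not depend on $\kappa$, that it is the same for real-valued measures, and that it is positive exactly if there is a normal ideal on $\omega_1$ whose positive sets form a union of $\aleph_1$ many $\sigma$-complete filters. Hence a positive answer yields an inner model with a Woodin cardinal and contradicts $\MA_{\omega_1}$. We then force a model of $\CH$ in which the answer is positive although there is no $\omega_1$-dense ideal on $\omega_1$.
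\end{abstract}

\section{Introduction}

\subsection{History of Ulam's problem}

By Ulam's theorem \cite{ulam}, a small uncountable cardinal $\kappa$ carries no $\sigma$-additive probability measure that vanishes on points and is defined on all of $\Pow(\kappa)$. Ulam went on to ask how many measures are needed if they are allowed to share the work. Two-valued measures correspond to $\sigma$-complete filters, so let us say that a family $\mathcal F$ of $\sigma$-complete nonprincipal filters on $\kappa$ \emph{measures} $\kappa$ if for every $A\subseteq\kappa$, one of $A$ and $\kappa- A$ belongs to a member of $\mathcal F$. Following \cite{lietz}, we write $\Ulam(\kappa)$ for the least size of such a family. Countably many filters never suffice.

\begin{thmh}[Alaoglu--Erd\H{o}s, \cite{erdos}]\label{thm:ae}
If $\kappa$ is uncountable and below the least weakly inaccessible cardinal, then $\Ulam(\kappa)\geq\omega_1$.
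\end{thmh}

The next case became known as Ulam's problem. For $\kappa=\omega_1$ it is on the problem list of Erd\H{o}s and Hajnal \cite{eh}.

\begin{queh}[Ulam]
Can $\Ulam(\kappa)=\omega_1$ hold for such a cardinal $\kappa$?
\end{queh}

Prikry \cite{prikry72,prikry76} proved that $\Ulam(\omega_1)>\omega_1$ is consistent, and that it follows from Kurepa's hypothesis. Further negative results are due to Grzegorek \cite{grz} and Taylor \cite{taylor80}. Using work of Baumgartner, Hajnal and M\'at\'e \cite{bhm}, Taylor also found out what it takes to solve the problem with normal filters.

\begin{thmh}[Taylor, \cite{taylor79}]\label{thm:taylor}
There are $\aleph_1$ many normal filters which measure $\omega_1$ iff there is a $\sigma$-complete $\omega_1$-dense ideal on $\omega_1$, iff there is a normal $\omega_1$-dense ideal on $\omega_1$. These statements fail under $\MA_{\omega_1}$.
\end{thmh}

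From then on, attention shifted to dense ideals.

\begin{thmh}[Woodin, see \cite{foreman,woodin}]\label{thm:woodin}
The existence of a normal $\omega_1$-dense ideal on $\omega_1$ is equiconsistent with infinitely many Woodin cardinals. Relative to an almost huge cardinal, it is consistent together with $\CH$.
\end{thmh}

More recently, Lietz \cite{lietz} forced from large cardinals that $\NS$ itself is $\omega_1$-dense, and Eskew and Hayut \cite{eskewhayut} obtained dense ideals on all successors of regular cardinals at once.

Theorem \ref{thm:woodin} shows that a positive answer to Ulam's problem is consistent, and the problem is often identified with the existence of a dense ideal. However, Theorem \ref{thm:taylor} is about normal filters on $\omega_1$, whereas Ulam allows arbitrary $\sigma$-complete filters on an arbitrary small cardinal. This leaves the following question.

\begin{queh}\label{que:main}
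Does $\Ulam(\kappa)=\omega_1$ imply that there is an $\omega_1$-dense ideal on $\omega_1$? Does it at least imply that there is a saturated one?
\end{queh}

We will show that the answers are no and yes respectively. In fact, one property of ideals captures Ulam's problem exactly.

\begin{defnh}
A $\sigma$-complete nonprincipal ideal $I$ on $\omega_1$ is \emph{$(\omega_1,\omega)$-centered} if $I^+$ is the union of $\aleph_1$ many $\sigma$-complete nonprincipal filters.
\end{defnh}

An $\omega_1$-dense ideal is $(\omega_1,\omega)$-centered, and an $(\omega_1,\omega)$-centered ideal is saturated, even $(\aleph_2,\aleph_2,\aleph_0)$-saturated in the sense of Laver \cite{laver}.

\begin{thmh}\label{thm:A}
Suppose $\kappa$ is uncountable and below the least weakly inaccessible cardinal. The following are equivalent:
\begin{enumerate}[label=$(\roman*)$]
\item\label{A1} $\Ulam(\kappa)=\omega_1$.
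\item\label{A2} There are $\aleph_1$ many $\sigma$-additive probability measures, each defined on a $\sigma$-algebra on $\kappa$ and giving measure $0$ to every singleton, such that every subset of $\kappa$ is measurable for one of them.
\item\label{A3} There are $\sigma$-complete nonprincipal filters $F_\alpha$, $\alpha<\omega_1$, on $\kappa$ for which there are no pairwise disjoint sets $Z_\alpha\in F_\alpha^+$.
\item\label{A4} There is a normal $(\omega_1,\omega)$-centered ideal on $\omega_1$.
\end{enumerate}
\end{thmh}

\begin{corh}\label{cor:A}
Suppose $\Ulam(\kappa)=\omega_1$ for some $\kappa$ as above. Then there is an inner model with a Woodin cardinal and there is no uncountable $Q$-set. In particular, $\MA_{\omega_1}$ fails.
\end{corh}

Thus Martin's Axiom for $\aleph_1$ many dense sets answers Ulam's problem negatively, with no normality assumption. On the other hand, normality cannot be removed from Theorem \ref{thm:taylor}.

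\begin{thmh}\label{thm:B}
Assume $\CH$ and that there is a normal $\omega_1$-dense ideal on $\omega_1$. Then there is a cardinal preserving forcing $\UU$ of size $\aleph_1$ such that in $V^{\UU}$
\begin{enumerate}[label=$(\roman*)$]
\item $\CH$ holds,
\item $\Ulam(\omega_1)=\omega_1$ and
\item there is no $\sigma$-complete $\omega_1$-dense ideal on $\omega_1$.
\end{enumerate}
\end{thmh}

The proof of Theorem \ref{thm:A} uses classical tools, namely Ulam matrices and, in Lemma \ref{lem:wide}, a variant of a refinement argument from \cite{bhm}. The new step is Lemma \ref{lem:dichotomy}. The forcing $\UU$ adds $\aleph_1$ many Cohen reals in a way that forgets how they were added. This idea comes from Woodin's construction of a dense ideal and from Eskew's anonymous collapse \cite{eskewdense}. Conditions which are themselves small forcings also appear in \cite{eskewhayut}. In those papers the purpose is to produce dense ideals, while we use it to destroy them. On cardinals above $\omega_1$, Eskew \cite{eskewnonreg} has separated density from a different weakening, nonregularity. On $\omega_1$, a nonregular ideal is somewhere dense \cite{taylor79}.

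We do not determine the exact consistency strength of $\Ulam(\omega_1)=\omega_1$. Corollary \ref{cor:A} and Theorem \ref{thm:woodin} place it between one Woodin cardinal and infinitely many.

\section{Notation}

\begin{conv}
A \emph{filter on a set $X$} is always proper and $\sigma$-complete and contains the complement of every singleton. An \emph{ideal on $X$} is the dual of such a filter. This does not apply to generic filters.
\end{conv}

\begin{defn}
Suppose $F$ is a filter on $X$.
\begin{enumerate}[label=$(\roman*)$]
\item $A\subseteq X$ is \emph{$F$-null} if $X-A\in F$, and \emph{$F$-positive} otherwise. $F^+$ is the set of $F$-positive sets. For an ideal $I$ on $X$ we put $I^+=\Pow(X)-I$.
\item For $A\in F^+$, $F\res A$ is the filter generated by $F\cup\{A\}$.
\item If all fibers of $g\colon X\to Y$ are $F$-null, then $g_*F$ is the filter $\{B\subseteq Y\mid g^{-1}[B]\in F\}$.
\item $S\subseteq X$ \emph{splits} $F$ if both $S$ and $X-S$ are $F$-positive.
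\item A \emph{disjoint refinement} of a sequence $\langle F_\alpha\mid\alpha<\omega_1\rangle$ of filters is a sequence of pairwise disjoint sets $Z_\alpha\in F_\alpha^+$. The $F_\alpha$ need not be distinct.
\end{enumerate}
\end{defn}

So a family of filters measures $X$ iff no set splits all its members. Note that $F\subseteq G$ implies $G^+\subseteq F^+$. An ideal $I$ on $\omega_1$ is \emph{saturated} if $\Pow(\omega_1)/I$ is $\omega_2$-c.c., and \emph{$\omega_1$-dense} if this algebra has a dense subset of size $\aleph_1$. We will use the following standard facts.

\begin{fact}[Ulam, \cite{ulam}]\label{fact:matrix}
There are sets $A_{n,\xi}\subseteq\omega_1$, for $n<\omega$ and $\xi<\omega_1$, which are pairwise disjoint for each fixed $n$, such that for every filter $F$ on $\omega_1$ there is an $n$ for which uncountably many $A_{n,\xi}$ are $F$-positive. Consequently, every $F$-positive set contains $\aleph_1$ many pairwise disjoint $F$-positive sets.
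\end{fact}

\begin{fact}[Taylor, \cite{taylor79}, see also \cite{eskewnonreg}]\label{fact:normalize}
If $I$ is a saturated ideal on $\omega_1$, then there is $A\in I^+$ such that some permutation of $\omega_1$ maps the ideal $\{B\subseteq\omega_1\mid B\cap A\in I\}$ to a normal ideal.
\end{fact}

\begin{fact}[see \cite{foreman}]\label{fact:ultrapower}
If $I$ is a normal saturated ideal on $\omega_1$ and $G$ is generic for $\Pow(\omega_1)/I$, then the generic ultrapower $j\colon V\to M\subseteq V[G]$ is wellfounded and has critical point $\omega_1^V$. Moreover, $j(\omega_1^V)=\omega_2^V=\omega_1^{V[G]}$ and $M$ is closed under $\omega$-sequences in $V[G]$.
\end{fact}

\section{Families of Filters on $\omega_1$}

We try to build a disjoint refinement of a given sequence of filters and analyze how this can fail. When we reserve sets for $\aleph_1$ many filters at once, their union may belong to some other filter even though each single set is null for it. The first lemma shows how to avoid that.

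\begin{lemm}\label{lem:diag}
Let $T,T'\subseteq\omega_1$. Suppose that
\begin{enumerate}[label=$(\roman*)$]
\item $B_{\alpha,l}$, for $\alpha\in T$ and $l<\omega_1$, are pairwise disjoint subsets of $X$ and
\item $E_\beta$, for $\beta\in T'$, are filters on $X$ such that $\bigcup_{l<\omega_1}B_{\alpha,l}$ is $E_\beta$-null for all $\alpha\in T$.
\end{enumerate}
Then there is $k\colon T\to\omega_1$ such that $Y_k=\bigcup_{\alpha\in T}B_{\alpha,k(\alpha)}$ belongs to no $E_\beta$.
\end{lemm}

\begin{proof}
For every $\beta\in T'$ for which this is possible, pick $k_\beta$ with $Y_{k_\beta}\in E_\beta$. Choose $k(\alpha)$ different from $k_\beta(\alpha)$ for all $\beta\leq\alpha$ for which $k_\beta$ is defined. If $Y_k\in E_\beta$, then $k_\beta$ is defined and $Y_k\cap Y_{k_\beta}\in E_\beta$. But
$$Y_k\cap Y_{k_\beta}\subseteq\bigcup_{\alpha\in T\cap\beta}\ \bigcup_{l<\omega_1}B_{\alpha,l},$$
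which is a countable union of $E_\beta$-null sets.
\end{proof}

The following dichotomy is the key to Theorem \ref{thm:A}.

\begin{lemm}\label{lem:dichotomy}
Suppose $\langle F_\alpha\mid\alpha<\omega_1\rangle$ is a sequence of filters on $\omega_1$. Then there are filters $G_\alpha\supseteq F_\alpha$ and pairwise disjoint sets $Z_\alpha\subseteq\omega_1$ such that for every $\alpha<\omega_1$ at least one of the following holds:
\begin{enumerate}[label=$(\alph*)$]
\item\label{alt:a} $Z_\alpha\in G_\alpha^+$.
\item\label{alt:b} Every $G_\alpha$-positive set belongs to $G_\beta$ for some $\beta<\omega_1$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Fact \ref{fact:matrix}, we can recursively choose $n(\alpha)<\omega$ and pairwise distinct ordinals $\xi(\alpha)$ so that $A_\alpha=A_{n(\alpha),\xi(\alpha)}$ is $F_\alpha$-positive. Put
$$T_n=\{\alpha\mid n(\alpha)=n\}\quad\text{and}\quad T_{>n}=\{\beta\mid n(\beta)>n\}.$$
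For each $n$, the sets $A_\alpha$ with $\alpha\in T_n$ are pairwise disjoint.

The construction has $\omega$ rounds. Round $n$ defines $G_\alpha$ and $Z_\alpha$ for $\alpha\in T_n$, and we put $Y_n=\bigcup_{\alpha\in T_n}Z_\alpha$. At the start of round $n$ we have, for each $\beta$ with $n(\beta)\geq n$, a filter $F^n_\beta\supseteq F_\beta$ such that
$$A_\beta-\bigcup_{m<n}Y_m\in F^n_\beta .$$
We begin with $F^0_\beta=F_\beta\res A_\beta$, and we will have $F^n_\beta\subseteq F^{n+1}_\beta$ whenever both are defined.

Let us describe round $n$. Set $G_\alpha=F^n_\alpha$ for $\alpha\in T_n$. For $\beta\in T_{>n}$ we define a filter $E_\beta\supseteq F^n_\beta$ by cases.

\noindent\underline{Case 1:} Some $A_\alpha$ with $\alpha\in T_n$ is $F^n_\beta$-positive. Choose one such $\alpha$ and let $E_\beta=F^n_\beta\res A_\alpha$.

\noindent\underline{Case 2:} Otherwise, let $E_\beta=F^n_\beta$.

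Call $\alpha\in T_n$ \emph{free} if there is a $G_\alpha$-positive set $B_\alpha$ which belongs to no $E_\beta$, $\beta\in T_{>n}$. By shrinking it, we may assume $B_\alpha\subseteq A_\alpha-\bigcup_{m<n}Y_m$. For free $\alpha$, use Fact \ref{fact:matrix} to find pairwise disjoint $G_\alpha$-positive sets $B_{\alpha,l}\subseteq B_\alpha$, $l<\omega_1$. Lemma \ref{lem:diag} applies to these sets and the filters $E_\beta$ from Case 2, and gives a function $k$. Let $Z_\alpha=B_{\alpha,k(\alpha)}$ if $\alpha$ is free and $Z_\alpha=\emptyset$ if it is not.

\begin{claim}
$Y_n\notin E_\beta$ for all $\beta\in T_{>n}$.
\end{claim}
\begin{proof}
In Case 2 this is the choice of $k$. In Case 1 we have $A_\alpha\in E_\beta$ for some $\alpha\in T_n$, so $Y_n\in E_\beta$ would give $Z_\alpha=Y_n\cap A_\alpha\in E_\beta$. But $Z_\alpha$ is either empty or contained in $B_\alpha$, and $B_\alpha\notin E_\beta$.
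\end{proof}

We can thus finish the round by setting $F^{n+1}_\beta=E_\beta\res(\omega_1-Y_n)$.

The sets $Z_\alpha$ are pairwise disjoint, and \ref{alt:a} holds for free $\alpha$. If $\alpha\in T_n$ is not free, then every $G_\alpha$-positive set belongs to one of the filters $E_\beta$ of round $n$. As $E_\beta\subseteq F^{n+1}_\beta\subseteq G_\beta$, we get \ref{alt:b}.
\end{proof}

Alternative \ref{alt:b} alone does not give a centered ideal, since the filters $G_\beta$ may contain $G_\alpha$-null sets. We get around this by applying the lemma twice.

\begin{prop}\label{prop:centered}
Suppose some $\omega_1$-sequence of filters on $\omega_1$ has no disjoint refinement. Then there is a normal $(\omega_1,\omega)$-centered ideal on $\omega_1$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:dichotomy} to such a sequence. Alternative \ref{alt:a} cannot hold for all indices, so \ref{alt:b} holds for some $\alpha$. Every set or its complement is $G_\alpha$-positive, hence the filters $G_\beta$ measure $\omega_1$.

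Now start over with a sequence $\langle F_\alpha\mid\alpha<\omega_1\rangle$ that measures $\omega_1$, and let $G_\alpha$, $Z_\alpha$ be given by Lemma \ref{lem:dichotomy} for this sequence. If $\alpha$ satisfies \ref{alt:a}, pick $Z'_\alpha\subseteq Z_\alpha$ so that $Z'_\alpha$ and $Z_\alpha-Z'_\alpha$ are both $G_\alpha$-positive. Let $S$ be the union of these sets $Z'_\alpha$, and let
$$D=\{\alpha<\omega_1\mid S\text{ does not split }G_\alpha\}.$$
Since the $F_\alpha$ measure $\omega_1$ and $F_\alpha\subseteq G_\alpha$, the set $D$ is nonempty. As $S$ splits $G_\alpha$ whenever \ref{alt:a} holds, every $\alpha\in D$ satisfies \ref{alt:b}.

\begin{claim}
If $\alpha\in D$ and $C\in G_\alpha^+$, then $C\in G_\beta$ for some $\beta\in D$.
\end{claim}
\begin{proof}
Let $S'$ be whichever of $S$ and $\omega_1-S$ belongs to $G_\alpha$. Then $C\cap S'$ is $G_\alpha$-positive, so $C\cap S'\in G_\beta$ for some $\beta$ by \ref{alt:b}. It follows that $C\in G_\beta$, and also that $S'\in G_\beta$, which means $\beta\in D$.
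\end{proof}

Let $I$ be the ideal of sets which are $G_\alpha$-null for all $\alpha\in D$. By the claim,
$$I^+=\bigcup_{\alpha\in D}G_\alpha^+=\bigcup_{\alpha\in D}G_\alpha,$$
so $I$ is $(\omega_1,\omega)$-centered. Among any $\aleph_2$ many $I$-positive sets, two lie in the same $G_\alpha$ and so have $I$-positive intersection. Thus $I$ is saturated. Let $A$ be as in Fact \ref{fact:normalize}. The positive sets of the ideal $\{B\mid B\cap A\in I\}$ are exactly the members of those $G_\alpha$, $\alpha\in D$, which contain $A$. So this ideal is $(\omega_1,\omega)$-centered, and so is its normal copy.
\end{proof}

\section{Families of Filters on Larger Cardinals}

We reduce the general case to $\omega_1$ by dividing filters into two kinds.

\begin{defn}
A filter $F$ is \emph{wide} if there are $\aleph_2$ many pairwise disjoint $F$-positive sets. Otherwise it is \emph{narrow}.
\end{defn}

If $F$ is narrow, then so are all filters of the form $F\res A$ or $g_*F$. Narrow filters can be projected to $\omega_1$ simultaneously.

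\begin{lemm}\label{lem:narrow}
Suppose $\kappa$ is below the least weakly inaccessible cardinal and $\mathcal F$ is a family of at most $\aleph_1$ many narrow filters on $\kappa$. Then there is $g\colon\kappa\to\omega_1$ such that for every $F\in\mathcal F$ there is $A\in F^+$ for which all fibers of $g$ are $F\res A$-null.
\end{lemm}

\begin{proof}
We use induction on $\kappa$. For $\kappa\leq\omega_1$, the inclusion map works.

Suppose $\kappa=\mu^+$ with $\mu\geq\omega_1$. Fix injections $e_\gamma\colon\gamma\to\mu$ for $\gamma<\kappa$, and put
$$C_{\xi,\eta}=\{\gamma<\kappa\mid\xi<\gamma\wedge e_\gamma(\xi)=\eta\}.$$
For fixed $\eta<\mu$ these sets are pairwise disjoint, so for each $F\in\mathcal F$ at most $\aleph_1$ many of them are $F$-positive. Hence there is $\xi<\kappa$ such that $C_{\xi,\eta}$ is $F$-null for all $\eta<\mu$ and all $F\in\mathcal F$. Let $h\colon\kappa\to\mu$ be injective on $\xi+1$ with $h(\gamma)=e_\gamma(\xi)$ for $\gamma>\xi$. All fibers of $h$ are null for all $F\in\mathcal F$. If $g'$ works for $\{h_*F\mid F\in\mathcal F\}$, then $g'\circ h$ works for $\mathcal F$.

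Suppose $\kappa$ is singular. Partition $\kappa$ into sets $X_i$, $i<\mathrm{cf}(\kappa)$, each of size less than $\kappa$, and let $h(x)=i$ for $x\in X_i$. By induction, choose $g_i\colon X_i\to\omega_1$ that works for the filters which those $F\in\mathcal F$ with $X_i\in F^+$ induce on $X_i$. Also choose $g'\colon\mathrm{cf}(\kappa)\to\omega_1$ that works for the filters $h_*F$, where $F\in\mathcal F$ and all $X_i$ are $F$-null. Then
$$x\mapsto(g_{h(x)}(x),g'(h(x)))$$
works for $\mathcal F$, after identifying $\omega_1\times\omega_1$ with $\omega_1$.
\end{proof}

Wide filters can always be dealt with.

\begin{lemm}\label{lem:wide}
Suppose $\langle F_\alpha\mid\alpha<\omega_1\rangle$ is a sequence of filters on $X$ and let $W=\{\alpha\mid F_\alpha\text{ is wide}\}$. Then there are pairwise disjoint $Z_\alpha\in F_\alpha^+$, $\alpha\in W$, such that $\bigcup_{\alpha\in W}Z_\alpha\notin F_\beta$ for all $\beta\notin W$.
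\end{lemm}

\begin{proof}
For $\gamma\in W$, fix pairwise disjoint $F_\gamma$-positive sets $C^\gamma_\nu$, $\nu<\omega_2$. For an interval $J\subseteq\omega_2$, write $C^\gamma(J)=\bigcup_{\nu\in J}C^\gamma_\nu$. Say that $\alpha$ \emph{follows} $\gamma$ if for every $\nu<\omega_2$ there is $\nu'<\omega_2$ with $C^\gamma([\nu,\nu'))\in F_\alpha^+$. In that case $F_\alpha$ is wide. Every $\alpha\in W$ follows itself, so we may let $f(\alpha)$ be the least $\gamma\in W$ that $\alpha$ follows.

As there are only $\aleph_1$ many pairs $(\alpha,\gamma)$, we can find $\nu_0<\omega_2$ such that $C^\gamma([\nu_0,\nu'))$ is $F_\alpha$-null for all $\nu'<\omega_2$ whenever $\alpha$ does not follow $\gamma$. Next, recursively choose pairwise disjoint bounded intervals $J_{\alpha,l}\subseteq[\nu_0,\omega_2)$, for $\alpha\in W$ and $l<\omega_1$, with $C^{f(\alpha)}(J_{\alpha,l})\in F_\alpha^+$. Let $\nu_1<\omega_2$ be above all of them and put $R_\gamma=C^\gamma([\nu_0,\nu_1))$. Then $R_\gamma$ is $F_\beta$-null for $\beta\notin W$, and it is $F_\alpha$-null for $\alpha\in W$ with $f(\alpha)>\gamma$. So the sets
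$$B_{\alpha,l}=C^{f(\alpha)}(J_{\alpha,l})-\bigcup_{\gamma\in W\cap f(\alpha)}R_\gamma$$
are $F_\alpha$-positive and pairwise disjoint. Moreover, $\bigcup_{l<\omega_1}B_{\alpha,l}\subseteq R_{f(\alpha)}$ is $F_\beta$-null for all $\beta\notin W$. Let $k$ be given by Lemma \ref{lem:diag} and put $Z_\alpha=B_{\alpha,k(\alpha)}$.
\end{proof}

We are ready for the first main result.

\begin{proof}[Proof of Theorem \ref{thm:A}]
\ref{A4}$\Rightarrow$\ref{A1}: Suppose $I^+=\bigcup_{i<\omega_1}F_i$. Every subset of $\omega_1$ or its complement is $I$-positive, so the filters $\{A\subseteq\kappa\mid A\cap\omega_1\in F_i\}$ measure $\kappa$. The lower bound is Theorem \ref{thm:ae}.

\ref{A1}$\Rightarrow$\ref{A2}: A filter and its dual ideal together form a $\sigma$-algebra which carries the obvious two-valued measure.

\ref{A2}$\Rightarrow$\ref{A3}: Assume \ref{A3} fails and let $\mu_\alpha$, $\alpha<\omega_1$, be probability measures on $\sigma$-algebras on $\kappa$ that give measure $0$ to all singletons. Let $F_\alpha$ be the filter generated by the sets of $\mu_\alpha$-measure one. Take a disjoint refinement of a sequence that lists each $F_\alpha$ uncountably often. This gives pairwise disjoint sets $Z_{\alpha,l}\in F_\alpha^+$ for $\alpha,l<\omega_1$. Put $Z_\alpha=\bigcup_{l<\omega_1}Z_{\alpha,l}$.

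\begin{claim}
For every $\alpha$ there is $l(\alpha)$ such that $Z_{\alpha,l(\alpha)}$ is not of the form $Z_\alpha\cap C$ with $C$ $\mu_\alpha$-measurable.
\end{claim}
\begin{proof}
Suppose $Z_{\alpha,l}=Z_\alpha\cap C_l$ with $C_l$ measurable for all $l<\omega_1$. Let $E\supseteq Z_\alpha$ be measurable of least possible measure. Each $C_l\cap E$ has positive measure, as it contains $Z_{\alpha,l}$. For $l\neq l'$, the set $C_l\cap C_{l'}\cap E$ is a measurable subset of $E-Z_\alpha$, so it is null. A probability space has no such uncountable family.
\end{proof}

It follows that $\bigcup_{\alpha<\omega_1}Z_{\alpha,l(\alpha)}$ is measurable for no $\mu_\alpha$. So \ref{A2} fails.

\ref{A3}$\Rightarrow$\ref{A4}: Assume \ref{A4} fails. By Proposition \ref{prop:centered}, all $\omega_1$-sequences of filters on $\omega_1$ have disjoint refinements. Let $\langle F_\alpha\mid\alpha<\omega_1\rangle$ be a sequence of filters on $\kappa$. Let $W$ and $Z_\alpha$, $\alpha\in W$, be as in Lemma \ref{lem:wide}, and put $Y=\bigcup_{\alpha\in W}Z_\alpha$. Apply Lemma \ref{lem:narrow} to the narrow filters $F_\beta\res(\kappa-Y)$, $\beta\notin W$. We get $g\colon\kappa\to\omega_1$ and filters $F'_\beta\supseteq F_\beta\res(\kappa-Y)$ for which all fibers of $g$ are null. Choose pairwise disjoint sets $Z'_\beta\in(g_*F'_\beta)^+$ and let $Z_\beta=g^{-1}[Z'_\beta]-Y$ for $\beta\notin W$. Then $\langle Z_\alpha\mid\alpha<\omega_1\rangle$ is a disjoint refinement. So \ref{A3} fails.
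\end{proof}

Recall that $X\subseteq2^\omega$ is a \emph{$Q$-set} if every subset of $X$ is a countable union of relatively closed sets. Under $\MA_{\omega_1}$, all sets of reals of size $\aleph_1$ are $Q$-sets \cite{ms}.

\begin{proof}[Proof of Corollary \ref{cor:A}]
By Theorem \ref{thm:A} there is a normal $(\omega_1,\omega)$-centered ideal $I$, say $I^+=\bigcup_{i<\omega_1}F_i$. It is saturated. By the theorem of Steel and Jensen--Steel \cite{js}, a normal saturated ideal on $\omega_1$ yields an inner model with a Woodin cardinal.

Suppose there is an uncountable $Q$-set. Then there is one of size $\aleph_1$, and we use it to topologize $\omega_1$. Let $K_i$ be the intersection of all closed sets in $F_i$. The topology is second countable, so $K_i$ is the intersection of countably many of these sets. Hence $K_i\in F_i$, and in particular $K_i$ is uncountable. Every $A\in I^+$ is a countable union of closed sets. One of them is $I$-positive and thus belongs to some $F_i$, so $K_i\subseteq A$. On the other hand, a recursion of length $\omega_1$ produces $S\subseteq\omega_1$ such that $S$ and $\omega_1-S$ both meet every $K_i$. Then neither $S$ nor $\omega_1-S$ is $I$-positive, which is absurd.
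\end{proof}

\section{Forcing ``$\Ulam(\omega_1)=\omega_1$ and No Ideal Is $\omega_1$-Dense''}

The usual way to get rid of dense ideals is to add $\aleph_1$ many Cohen reals. This is too crude for us. An $(\omega_1,\omega)$-centered ideal gives, among any $\aleph_2$ many subsets of $\omega_1$, infinitely many such that their intersection or the intersection of their complements is uncountable, and this property fails in the Cohen extension (see \cite{eskewnonreg}). We therefore add Cohen reals in such a way that the image of the generic under a generic ultrapower can also be obtained from a forcing with countable conditions.

\subsection{The forcing $\UU$}

For countable $\alpha$, we identify $\Pow(\alpha)$ with the Polish space $2^\alpha$. Borel sets are interpreted in generic extensions via their codes. Forcings are preorders with a largest element $1$.

\begin{defn}
Conditions in $\UU$ are hereditarily countable quadruples
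$$p=(\alpha_p,\BB_p,\tau_p,b_p)$$
where $\alpha_p<\omega_1$, $\BB_p$ is a forcing, $\tau_p$ is a $\BB_p$-name for a subset of $\alpha_p$ and $b_p\in\BB_p$. If $\alpha\leq\alpha_p$ and $N\subseteq\Pow(\alpha)$ is Borel, then $p$ \emph{guarantees} $N$ if
$$b_p\forces_{\BB_p}\tau_p\cap\alpha\in N.$$
We let $q\leq p$ iff $\alpha_q\geq\alpha_p$ and $q$ guarantees every Borel set that $p$ guarantees.

$\dot\Gamma$ is the canonical $\UU$-name for the set of all $\xi$ such that some $p$ in the generic filter satisfies $\xi<\alpha_p$ and $b_p\forces\xi\in\tau_p$.
\end{defn}

A condition with $\alpha_p=0$ is largest, and under $\CH$ the size of $\UU$ is $\aleph_1$.

\begin{rem}\label{rem:extend}
Suppose $(\alpha,\BB,\tau,b)$ and $(\alpha',\BB',\tau',b')$ are conditions with $\alpha\leq\alpha'$, that $\BB$ is a regular suborder of $\BB'$, and that $b'\leq b$ forces $\tau'\cap\alpha=\tau$. Then $(\alpha',\BB',\tau',b')\leq(\alpha,\BB,\tau,b)$. We will use this frequently, identifying $b\in\BB$ with $(b,1)\in\BB\times\CC$.
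\end{rem}

The point of the definition is that, up to strengthening $b_p$, every extension of $p$ can be simulated by adding one Cohen real to $\BB_p$.

\begin{lemm}\label{lem:simulate}
Suppose $r\leq p=(\alpha,\BB,\tau,b)$ and $\CC$ is a hereditarily countable atomless forcing. Then there are $b'\leq b$ in $\BB$ and a $\BB\times\CC$-name $\sigma$ for a subset of $\alpha_r$ such that
$$b'\forces\sigma\cap\alpha=\tau\quad\text{and}\quad(\alpha_r,\BB\times\CC,\sigma,b')\leq r.$$
\end{lemm}

\begin{proof}
Let $\AAA$ be the Boolean completion of $\BB_r$ below $b_r$. For Borel $N\subseteq\Pow(\alpha)$, let $[N]\in\AAA$ be the Boolean value of ``$\tau_r\cap\alpha\in N$''. These values form a $\sigma$-subalgebra $\AAA_0$ of $\AAA$, and $\AAA_0$ is a complete subalgebra since $\AAA$ is c.c.c.. Let $\mathcal N$ be the collection of Borel sets $N$ with $[N]=0$. It is closed under countable unions.

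As $\BB$ is c.c.c., there is $N_0\in\mathcal N$ for which the $\BB$-Boolean value of ``$\tau\in N_0$'' is largest possible. The condition $b$ does not force $\tau\in N_0$, since otherwise $r\leq p$ would guarantee $N_0$. So let $b'\leq b$ force $\tau\notin N_0$. Then $b'$ forces $\tau\notin N$ for all $N\in\mathcal N$.

Suppose $g\subseteq\BB$ is generic with $b'\in g$, and let $x=\tau^g$. Then
$$g_0=\{[N]\mid N\subseteq\Pow(\alpha)\text{ is a Borel set coded in }V\text{ and }x\in N\}$$
is an ultrafilter on $\AAA_0$, because $x$ avoids all sets in $\mathcal N$. It is generic over $V$: a maximal antichain of $\AAA_0$ is of the form $\{[N_n]\mid n<\omega\}$, and the complement of $\bigcup_n N_n$ is in $\mathcal N$. The quotient $\AAA/g_0$ has a countable dense subset, and $\CC$ is equivalent to Cohen forcing. So forcing with $\CC$ over $V[g]$ adds a generic for $\AAA/g_0$, and thereby an $\AAA$-generic $h\supseteq g_0$ over $V$. We have $\tau_r^h\cap\alpha=x$, as $h\cap\AAA_0=g_0$. Also, $\tau_r^h$ lies in every Borel subset of $\Pow(\alpha_r)$ that $r$ guarantees. Let $\sigma$ be a nice name which $b'$ forces to denote $\tau_r^h$.
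\end{proof}

\begin{lemm}\label{lem:meet}
Suppose $(\alpha,\BB,\tau,1)\in\UU$, $\CC$ is a hereditarily countable atomless forcing and $D\subseteq\UU$ is dense open. Then there are a countable $\beta\geq\alpha$, a $\BB\times\CC$-name $\sigma$ for a subset of $\beta$ and a maximal antichain $A\subseteq\BB$ such that
\begin{enumerate}[label=$(\roman*)$]
\item $\forces_{\BB\times\CC}\sigma\cap\alpha=\tau$ and
\item $(\beta,\BB\times\CC,\sigma,a)\in D$ for all $a\in A$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Lemma \ref{lem:simulate}, for densely many $a\in\BB$ there are $r_a\in D$ and a name $\sigma_a$ such that $a\forces\sigma_a\cap\alpha=\tau$ and $(\alpha_{r_a},\BB\times\CC,\sigma_a,a)\leq r_a$. Let $A$ be a maximal antichain of such conditions. It is countable, so $\beta=\sup_{a\in A}\alpha_{r_a}$ is countable. Let $\sigma$ be a nice name which each $a\in A$ forces to be equal to $\sigma_a$.
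\end{proof}

\begin{lemm}\label{lem:proper}
Every countable subset of $V$ in $V^{\UU}$ is covered by a countable set in $V$. If $\CH$ holds, then $\UU$ preserves cardinals and $\CH$.
\end{lemm}

\begin{proof}
Let $p=(\alpha_0,\BB_0,\tau_0,b)$ and let $D_n$, $n<\omega$, be dense open. Let $\CC$ be Cohen forcing. Apply Lemma \ref{lem:meet} to $D_0,D_1,\dots$ in turn. This gives $\alpha_n$, $\tau_n$, forcings $\BB_{n+1}=\BB_n\times\CC$ and maximal antichains $A_n\subseteq\BB_n$. Let $\alpha=\sup_n\alpha_n$, let $\BB=\bigcup_n\BB_n$ be the finite support product and let $\tau$ be a name for $\bigcup_n\tau_n$. For $a\in\BB$ put $q_a=(\alpha,\BB,\tau,a)$. Then $q_b\leq p$, and $q_a\in D_n$ for $a\in A_n$.

The countable set $\{q_a\mid a\in A_n\}$ is predense below $q_b$. Indeed, given $r\leq q_b$, let $b'$ and $\sigma$ be as in Lemma \ref{lem:simulate}. If $b''\in\BB$ is below $b'$ and some $a\in A_n$, then $(\alpha_r,\BB\times\CC,\sigma,b'')$ extends both $r$ and $q_a$.

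So every name for a function from $\omega$ to $V$ is, below densely many conditions, determined by countably many conditions together with the values they decide. This gives the covering property, so $\omega_1$ is preserved. Under $\CH$ we have $|\UU|=\aleph_1$, so larger cardinals are preserved, and there are only $\aleph_1$ many such descriptions of reals.
\end{proof}

\subsection{Lifting the generic ultrapower}

For the rest of this section, assume $\CH$ and let $I$ be a normal $\omega_1$-dense ideal on $\omega_1$. We use the following notation.
\begin{itemize}
\item $\kappa=\omega_1^V$ and $\lambda=\omega_2^V$.
\item $\PP$ is a dense subset of $(\Pow(\omega_1)/I)^+$ of size $\kappa$.
\item $G$ is $\PP$-generic and $j\colon V\to M$ is the generic ultrapower.
\item $\UU$ denotes $\UU^V$.
\item $\QQ$ is the set of countable partial functions from $\lambda\times\kappa$ to $2$ in $V$, ordered by reverse inclusion. For $i<\lambda$, $\QQ_i$ and $\CC_i$ consist of the conditions with domain contained in $i\times\kappa$ and in $\{i\}\times\kappa$ respectively.
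\end{itemize}

By Fact \ref{fact:ultrapower}, $M$ and $V[G]$ have the same hereditarily countable sets. Whether a condition guarantees a Borel set is absolute between these models, so $j(\UU)$ is the forcing $\UU$ as computed in $V[G]$. Since $j(p)=p$ for $p\in\UU$, the order on $\UU$ is the restriction of the order on $j(\UU)$. By $\CH$, the forcings $\UU$, $\QQ_i$ and $\CC_i$ have size at most $\kappa$ in $V$, and they are hereditarily countable in $V[G]$. In particular, $\UU$ can be used as the second coordinate of a condition in $j(\UU)$. This provides master conditions.

\begin{lemm}\label{lem:master}
For every $p\in\UU$, we have $(\kappa,\UU,\dot\Gamma,p)\leq p$ in $j(\UU)$.
\end{lemm}

\begin{proof}
Work in $V[G]$ and fix $\alpha<\kappa$. We show for all Borel sets $N\subseteq\Pow(\alpha)$ and all $p\in\UU$ with $\alpha_p\geq\alpha$ that
$$\text{if $p$ guarantees $N$, then }p\forces_{\UU}\dot\Gamma\cap\alpha\in N.$$
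We use induction on the construction of $N$ from the sets $\{x\mid\xi\in x\}$ and $\{x\mid\xi\notin x\}$ by countable unions and intersections. The base cases follow from the definition of $\dot\Gamma$, since compatible conditions cannot guarantee disjoint sets. Intersections are immediate.

Suppose $p$ guarantees $\bigcup_nN_n$ and let $q\leq p$ be in $\UU$. Then $q\leq p$ in $j(\UU)$, so $q$ guarantees $\bigcup_nN_n$. Hence there are $n$ and $b\leq b_q$ such that $(\alpha_q,\BB_q,\tau_q,b)$ guarantees $N_n$. This condition lies in $\UU$ and extends $q$, and by induction it forces $\dot\Gamma\cap\alpha\in N_n$.
\end{proof}

\begin{lemm}\label{lem:lift}
There is a $\PP\times\UU\times\QQ$-name such that, whenever $G\times H\times K$ is generic, its value $\hat H$ has the following properties:
\begin{enumerate}[label=$(\hat H.\roman*)$]
\item\label{H1} $\hat H$ is $j(\UU)$-generic over $M$.
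\item\label{H2} $j[H]\subseteq\hat H$.
\item\label{H3} $M[\hat H]$ contains a real which is not in $V[G][H]$.
\end{enumerate}
\end{lemm}

\begin{proof}
First note that $2^\kappa=\lambda$ in $V$. Indeed, every $A\subseteq\kappa$ in $V$ equals $j(A)\cap\kappa\in M$. As $M$ satisfies $\CH$ and $\kappa$ is countable there, $\Pow(\kappa)^V$ has size at most $\lambda$ in $V[G]$, and $\PP$ preserves $\lambda^+$. Every subset of $j(\UU)$ in $M$ is represented by one of the $\lambda$ many functions from $\kappa$ to $\Pow(\UU)$ in $V$. So in $V[G]$ we can enumerate the dense open subsets of $j(\UU)$ that lie in $M$ as $\langle D_i\mid1\leq i<\lambda\rangle$.

Work in $V[G]$, where $\lambda=\omega_1$. Let $\AAA_i=\UU\times\QQ_i$, so that $\AAA_{i+1}\cong\AAA_i\times\CC_i$ and $\CC_i$ is atomless. By recursion on $i<\lambda$, we define ordinals $\alpha_i<\lambda$ and nice $\AAA_i$-names $\tau_i$ for subsets of $\alpha_i$ such that for $i\leq i'$
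$$\alpha_i\leq\alpha_{i'}\quad\text{and}\quad\forces_{\AAA_{i'}}\tau_{i'}\cap\alpha_i=\tau_i.$$
For $a\in\AAA_i$, we write $p_{i,a}$ for the condition $(\alpha_i,\AAA_i,\tau_i,a)\in j(\UU)$.
\begin{itemize}
\item Let $\alpha_0=\kappa$ and $\tau_0=\dot\Gamma$.
\item Let $\alpha_1=\kappa+\kappa$ and let $\tau_1$ be a name for $\dot\Gamma\cup\{\kappa+\xi\mid\dot c(0,\xi)=1\}$, where $\dot c$ names the function added by $\CC_0$.
\item If $i$ is a limit, let $\alpha_i=\sup_{l<i}\alpha_l$ and let $\tau_i$ be a name for $\bigcup_{l<i}\tau_l$.
\item For $i\geq1$, apply Lemma \ref{lem:meet} in $V[G]$ to $(\alpha_i,\AAA_i,\tau_i,1)$, $\CC_i$ and $D_i$. This gives $\alpha_{i+1}$, $\tau_{i+1}$ and a maximal antichain $A_i\subseteq\AAA_i$ such that $p_{i+1,a}\in D_i$ for all $a\in A_i$.
\end{itemize}
We fix a $\PP$-name for the result of this recursion.

By the product lemma, $H\times K$ is generic over $V[G]$. Define
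$$\hat H=\{r\in j(\UU)\mid\exists i<\lambda\ \exists a\in(H\times K)\cap\AAA_i\ \ p_{i,a}\leq r\}.$$
By Remark \ref{rem:extend}, $p_{i',a'}\leq p_{i,a}$ whenever $i\leq i'$ and $a'\leq a$. So $\hat H$ is a filter. It meets $D_i$ because $H\times K$ meets $A_i$, which proves \ref{H1}. Lemma \ref{lem:master} says that $p_{0,p}\leq p=j(p)$ for $p\in H$, which proves \ref{H2}.

For every $\xi<\alpha_1$, some $a\in(H\times K)\cap\AAA_1$ decides ``$\xi\in\tau_1$'', and $p_{1,a}\in\hat H$ then decides ``$\xi\in j(\dot\Gamma)$'' in the same way. Thus $\tau_1^{H\times K}=j(\dot\Gamma)^{\hat H}\cap\alpha_1$ belongs to $M[\hat H]$. This set codes a $\CC_0$-generic over $V[G][H]$, so it is not in $V[G][H]$. Copying it to $\omega$ along a bijection in $M$ gives \ref{H3}.
\end{proof}

\subsection{The model}

We need one more classical result.

\begin{fact}[Engelking--Kar\l owicz, \cite{ek}]\label{fact:ek}
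If $\kappa^{\omega}=\kappa$ and $|X|\leq2^\kappa$, then there is a set of $\kappa$ many functions from $X$ to $2$ such that every countable partial function from $X$ to $2$ is extended by one of them.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $H$ be $\UU$-generic over $V$. By Lemma \ref{lem:proper}, cardinals and $\CH$ are preserved in $V[H]$. By Lemma \ref{lem:lift}, forcing with $\PP\times\QQ$ over $V[H]$ adds an elementary embedding
$$j^+\colon V[H]\to M[\hat H]$$
which extends $j$.

\begin{claim}
$V[H]\models\Ulam(\omega_1)=\omega_1$.
\end{claim}
\begin{proof}
In $V$, let $\mathcal E$ be given by Fact \ref{fact:ek} for $X=\lambda\times\kappa$. Work in $V[H]$. For $s\in\PP$ and $e\in\mathcal E$, let $F_{s,e}$ be the set of all $A\subseteq\kappa$ for which there is $x\in([\lambda\times\kappa]^{\leq\omega})^V$ with
$$(s,e\res x)\forces_{\PP\times\QQ}\kappa\in j^+(A).$$
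This set is closed under supersets, does not contain $\emptyset$ and contains the complement of every singleton. Suppose $A_n\in F_{s,e}$ is witnessed by $x_n$ for $n<\omega$. By Lemma \ref{lem:proper}, there is a set $x\subseteq\lambda\times\kappa$ which is countable in $V$ and contains all $x_n$. Then $(s,e\res x)$ forces
$$\kappa\in\bigcap_{n<\omega}j^+(A_n)=j^+\Big(\bigcap_{n<\omega}A_n\Big).$$
So $F_{s,e}$ is a $\sigma$-complete filter.

Given $A\subseteq\kappa$, let $(s,c)\in\PP\times\QQ$ decide ``$\kappa\in j^+(A)$'' and let $e\in\mathcal E$ extend $c$. Then $A$ or $\kappa-A$ belongs to $F_{s,e}$. So these $\aleph_1$ many filters measure $\omega_1$.
\end{proof}

To exclude dense ideals, let $\mathcal A=\Pow(\kappa)^V$ and consider the statement
\begin{equation*}\tag{$\Phi(\mathcal A)$}
\begin{gathered}
\text{there is a bounded }y\subseteq\omega_1\text{ such that}\\
\text{every real lies in }L[A,y]\text{ for some }A\in\mathcal A.
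\end{gathered}
\end{equation*}

\begin{claim}
$\Phi(\mathcal A)$ fails in $V[H]$.
\end{claim}
\begin{proof}
Suppose $y\in V[H]$ witnesses $\Phi(\mathcal A)$. As $j^+(y)=y$, elementarity shows that every real of $M[\hat H]$ lies in $L[A,y]$ for some $A\in j(\mathcal A)$. Since $j(\mathcal A)\subseteq M\subseteq V[G]$, all these reals are in $V[G][H]$. This contradicts \ref{H3}.
\end{proof}

\begin{claim}
If there is an $\omega_1$-dense ideal on $\omega_1$ in $V[H]$, then $\Phi(\mathcal A)$ holds in $V[H]$.
\end{claim}
\begin{proof}
By Theorem \ref{thm:taylor}, we may assume that the ideal is normal. Let $G'$ be generic for it over $V[H]$ and let $k\colon V[H]\to N$ be the generic ultrapower. Both $\UU$ and the forcing which adds $G'$ have dense subsets of size $\kappa$, so the same is true of their iteration. Hence $V[H][G']=V[y]$, where $y\subseteq\kappa$ is a generic filter for some forcing in $V$ with underlying set $\kappa$. By Fact \ref{fact:ultrapower}, $\kappa$ is countable in $N$ and $y\in N$.

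Let $x\in N$ be a real. It is the evaluation by $y$ of a nice name in $V$, and this name is coded by some $A\in\mathcal A$. Since $A=k(A)\cap\kappa$, we get $x\in L[k(A),y]$, where $k(A)\in k(\mathcal A)$. Thus $N\models\Phi(k(\mathcal A))$, and $V[H]\models\Phi(\mathcal A)$ by elementarity.
\end{proof}

The last two claims show that there is no $\omega_1$-dense ideal on $\omega_1$ in $V[H]$.
\end{proof}

\begin{rem}
The filters $F_{s,e}$ all extend the club filter, since $\kappa\in j^+(C)$ for every club $C\subseteq\kappa$. So in Theorem \ref{thm:taylor}, ``normal'' cannot even be weakened to ``$\sigma$-complete and containing all clubs''.
\end{rem}

We close with three questions that our arguments leave open. Is $\Ulam(\omega_1)=\omega_1$ equiconsistent with infinitely many Woodin cardinals? Is it consistent with $2^{\omega}>\omega_2$? Does Theorem \ref{thm:A} hold for all uncountable $\kappa$ below the least measurable cardinal?

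\begin{thebibliography}{BHM75}

\bibitem[BHM75]{bhm} J.~E. Baumgartner, A. Hajnal and A. M\'at\'e. Weak saturation properties of ideals. In \emph{Infinite and Finite Sets}, Colloq. Math. Soc. J\'anos Bolyai 10, pages 137--158. North-Holland, 1975.

\bibitem[EK65]{ek} R. Engelking and M. Kar\l owicz. Some theorems of set theory and their topological consequences. \emph{Fund. Math.}, 57:275--285, 1965.

\bibitem[Erd50]{erdos} P. Erd\H{o}s. Some remarks on set theory. \emph{Proc. Amer. Math. Soc.}, 1:127--141, 1950.

\bibitem[EH71]{eh} P. Erd\H{o}s and A. Hajnal. Unsolved problems in set theory. In \emph{Axiomatic Set Theory}, Proc. Sympos. Pure Math. XIII, Part I, pages 17--48. AMS, 1971.

\bibitem[Esk16]{eskewdense} M. Eskew. Dense ideals and cardinal arithmetic. \emph{J. Symb. Log.}, 81:789--813, 2016.

\bibitem[Esk19]{eskewnonreg} M. Eskew. Nonregular ideals. arXiv:1901.02822, 2019.

\bibitem[EsH24]{eskewhayut} M. Eskew and Y. Hayut. Dense ideals. arXiv:2410.14359, 2024.

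\bibitem[For10]{foreman} M. Foreman. Ideals and generic elementary embeddings. In \emph{Handbook of Set Theory}, pages 885--1147. Springer, 2010.

\bibitem[Grz78]{grz} E. Grzegorek. On Ulam's problem on families of measures. In \emph{Abstracta. 6th Winter School on Abstract Analysis}, pages 45--48. Czechoslovak Academy of Sciences, 1978.

\bibitem[JS13]{js} R. Jensen and J. Steel. $K$ without the measurable. \emph{J. Symb. Log.}, 78:708--734, 2013.

\bibitem[Lav82]{laver} R. Laver. An $(\aleph_2,\aleph_2,\aleph_0)$-saturated ideal on $\omega_1$. In \emph{Logic Colloquium '80}, pages 173--180. North-Holland, 1982.

\bibitem[Lie24]{lietz} A. Lietz. Forcing ``$\NS$ is $\omega_1$-dense'' from large cardinals. arXiv:2403.09020, 2024.

\bibitem[MS70]{ms} D.~A. Martin and R.~M. Solovay. Internal Cohen extensions. \emph{Ann. Math. Logic}, 2:143--178, 1970.

\bibitem[Pri72]{prikry72} K. Prikry. On a problem of Erd\H{o}s, Hajnal and Rado. \emph{Discrete Math.}, 2:51--59, 1972.

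\bibitem[Pri76]{prikry76} K. Prikry. Kurepa's hypothesis and a problem of Ulam on families of measures. \emph{Monatsh. Math.}, 81:41--57, 1976.

\bibitem[Tay79]{taylor79} A.~D. Taylor. Regularity properties of ideals and ultrafilters. \emph{Ann. Math. Logic}, 16:33--55, 1979.

\bibitem[Tay80]{taylor80} A.~D. Taylor. On saturated sets of ideals and Ulam's problem. \emph{Fund. Math.}, 109:37--53, 1980.

\bibitem[Ula30]{ulam} S. Ulam. Zur Masstheorie in der allgemeinen Mengenlehre. \emph{Fund. Math.}, 16:140--150, 1930.

\bibitem[Woo10]{woodin} W.~H. Woodin. \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}. De Gruyter, second edition, 2010.

\end{thebibliography}

\end{document}
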